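# Directed Feedback Vertex Set in time 2^{O(k log\* k)} n^{O(1)}

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a deterministic, polynomial-space algorithm for Directed Feedback Vertex Set with running time $2^{O(k\log^* k)}n^{O(1)}$, where $k$ is the solution size and $\log^*$ is the iterated logarithm. This answers the long-standing question of whether the problem can be solved in time $2^{o(k\log k)}n^{O(1)}$. The same bound holds for Directed Subset Feedback Vertex Set, for which the best previous bound was $k^{O(k^2)}n^{O(1)}$, and for the arc-deletion versions of both problems. The proof uses only submodularity of cuts and maximum flow.

## 1. Introduction

In Directed Feedback Vertex Set (DFVS) we are given a digraph and an integer $k$, and we seek at most $k$ vertices that meet every directed cycle. In Directed Subset Feedback Vertex Set (Subset DFVS) some arcs are marked as special, and only cycles containing a special arc have to be met. This includes the variant with special vertices: mark all arcs leaving them. In the arc-deletion versions we choose $k$ arcs instead of $k$ vertices. In running times, $n$ is the size of the input.

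### Previous results

Chen, Liu, Lu, O'Sullivan and Razgon [4] solved DFVS in time $4^k k!\,n^{O(1)}$ in 2008. Lokshtanov, Ramanujan and Saurabh [10] made the dependence on the input size linear. The best bound so far is $k!\,2^{o(k)}n$, due to Xiong and Xiao [14].

Bonamy et al. [2], following [10], state as an open problem whether the dependence on $k$ can be improved to $2^{O(k)}$, or even to $2^{o(k\log k)}$. In September 2026, Lokshtanov, Saurabh and Xue [11] obtained single-exponential algorithms for planar digraphs. They describe the existence of a $2^{o(k\log k)}n^{O(1)}$ algorithm for general digraphs as a major open problem. On general digraphs, a 2-approximation can be found in time $2^{O(k)}n^{O(1)}$ [9].

For Subset DFVS, Chitnis, Cygan, Hajiaghayi and Marx [5] gave a $2^{O(k^3)}n^{O(1)}$ algorithm. Chu, Liu, Lokshtanov, Peng, Tian and Xiao [6] improved this to $k^{O(k^2)}n^{O(1)}$ in 2026. Both algorithms use shadow removal.

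### New result

Logarithms are base 2. We write $\log^* t$ for the least number of applications of $\log$ that takes $t$ to a value at most 1.

**Theorem 1.** DFVS, Subset DFVS and their arc-deletion versions can be solved deterministically in time $2^{O(k\log^* k)}n^{O(1)}$ and polynomial space.

| Problem | Previous dependence on $k$ | Theorem 1 |
|---|---|---|
| DFVS | $k!\,2^{o(k)}=2^{\Theta(k\log k)}$ [14] | $2^{O(k\log^* k)}$ |
| Subset DFVS | $2^{O(k^2\log k)}$ [6] | $2^{O(k\log^* k)}$ |

This settles the $2^{o(k\log k)}$ question. It does not settle the stronger question of whether $2^{O(k)}$ is possible. We have not optimized the constants or the polynomial factor.

### Approach and credits

A related approach appears in the work of Eiben, Rambaud and Wahlström on Symmetric Directed Multicut [7]. As in [4, 5], they use iterative compression [13] to obtain $O(k)$ terminals. They guess the topological order of the terminals in the digraph left by an unknown solution. They then handle one terminal's strong component at a time, using important cuts.

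In [7, Section 5.3], adapting an argument of [5], they also use important cuts to *learn which terminal objects lie in the unknown set reachable from a given terminal*. We use a similar learning step to find the order itself, and so avoid the $\Theta(k\log k)$ bits needed to guess it.

Suppose that, once the solution is deleted, a terminal $p$ reaches $a$ terminals and the tails of $c$ solution arcs. We show that these terminals can be identified with $O(a+c)$ guessed bits, however many terminals there are in total.

Now spend about $\log k$ bits to name a terminal $p$ that reaches more than $\log k$ terminals, and as few as possible subject to that. The terminals it reaches pay for its name. Every terminal strictly below $p$ reaches at most $\log k$ terminals, so we can recurse on groups of that size. Names inside such a group cost only about $\log\log k$ bits. The recursion has $O(\log^* k)$ levels, and each level costs $O(k)$ bits.

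The learning step, Lemma 3, is an interactive form of the flow argument of Chen, Liu and Lu [3] that bounds the number of Marx's important separators [12]. Related extensions of that bound appear in [1, 8]. Our version allows the target set to shrink during the search, and this takes the place of shadow removal.

## 2. Reduction to a compression problem

Digraphs may have loops and parallel arcs. Paths and cycles are directed, and every vertex reaches itself. For a vertex set $S$, an *$S$-cycle* is a cycle containing a vertex of $S$. Sections 3–5 prove the following theorem.

**Theorem 2.** Let $G$ be a digraph. Let $S,T\subseteq V(G)$ be disjoint sets such that $T$ meets every $S$-cycle, and let $t=|T|\ge1$. Given $G,S,T$ and $k$, one can find at most $k$ arcs meeting every $S$-cycle, or decide that there is no such set of arcs, in polynomial space and time
$$2^{(5t+15k)(2\log^* t+1)}\,n^{O(1)}.$$

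**Proof of Theorem 1 from Theorem 2.** It suffices to treat the subset versions, since all arcs may be declared special.

First reduce vertex deletion to arc deletion. Replace each vertex $v$ by an arc $v^-v^+$. Replace each original arc $uv$ by an arc $u^+v^-$, which is special exactly when $uv$ is. The cycles of the two digraphs correspond bijectively. A vertex solution gives an arc solution of the same size, consisting of arcs $v^-v^+$. Conversely, given an arc solution, select $v$ whenever a chosen arc has head $v^-$ or $v^+$. This gives a vertex solution that is no larger.

Next, in an arc-deletion instance, subdivide every special arc once. Call the result $G$, and let $S$ be the set of subdivision vertices. Deleting either half of a subdivided arc has the same effect on cycles as deleting the original arc. The task is therefore to meet all $S$-cycles of $G$ with at most $k$ arcs. Every arc of $G$ has an end outside $S$.

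Let $e_1,\dots,e_m$ be the arcs of $G$, and let $G_i=(V(G),\{e_1,\dots,e_i\})$. The empty set is a solution for $G_0$. Suppose $X_{i-1}$ is a solution for $G_{i-1}$ of size at most $k$. Choose an end outside $S$ from each arc of $X_{i-1}\cup\{e_i\}$. The resulting set $T$ is disjoint from $S$, meets every $S$-cycle of $G_i$, and has size at most $k+1$. Theorem 2 now either finds a solution $X_i$ for $G_i$ of size at most $k$, or shows that $G_i$, and hence $G$, has none. We make at most $m$ such calls. ∎

## 3. Exploring a hidden set

For a digraph $J$ and $M\subseteq V(J)$, let $\delta_J(M)$ be the set of arcs with tail in $M$ and head outside $M$. Put $d_J(M)=|\delta_J(M)|$. In this section we omit the subscript. The function $d$ is submodular:
$$d(M\cap M')+d(M\cup M')\le d(M)+d(M').$$

For disjoint, possibly empty, sets $K$ and $N$, a *$(K,N)$-set* is a set $M$ with $K\subseteq M\subseteq V(J)\setminus N$. Let $\lambda(K,N)$ be the least value of $d$ on such sets, and call a set attaining it *minimum*.

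The value $\lambda(K,N)$ cannot decrease when $K$ or $N$ grows. By submodularity, the minimum $(K,N)$-sets are closed under union and intersection. In particular, there is a unique largest one. Both this set and $\lambda(K,N)$ can be computed by maximum flow.

**Lemma 3 (exploration).** There is a deterministic polynomial-time procedure $\mathrm{Explore}(J,A,Z)$ with the following behavior.

Its input is a digraph $J$ and disjoint vertex sets $A$ and $Z$. We call $Z$ the *target set*. There is also a fixed *hidden set* $R\supseteq A$, every vertex of which is reachable from $A$ in $J[R]$. The procedure accesses $R$ only through questions "is $v\in R$?".

From time to time the procedure *reports* a vertex $z\in Z\cap R$. The caller then replaces $Z$ by any subset of $Z\setminus\{z\}$, and the procedure resumes. Finally it returns a set $K$ such that
$$R\subseteq K,\qquad K\cap Z=\emptyset,\qquad d(K)\le d(R),$$
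where $Z$ is the final target set. If it makes $r$ reports, it asks at most $4d(R)+2r$ questions in total.

**Proof.** Start with $K=A$ and $N=\emptyset$. Repeat the following round.

* **(a)** If some $z\in Z\setminus N$ satisfies $\lambda(K,N\cup\{z\})>\lambda(K,N)$, ask about one such $z$. If $z\in R$, report it. Otherwise add it to $N$.
* **(b)** If there is no such $z$, replace $K$ by the largest minimum $(K,N\cup Z)$-set. If now every arc of $\delta(K)$ has its head in $N$, return $K$. Otherwise choose an arc of $\delta(K)$ whose head $v$ is not in $N$, and ask about $v$.
  * If $v\notin R$, add $v$ to $N$.
  * If $v\in R\cap Z$, report $v$.
  * If $v\in R\setminus Z$, add $v$ to $K$. We call such a round an *advance*.

Ties are broken by a fixed order. Every question enlarges $K\cup N$ or shrinks $Z$, so there are $O(|V(J)|)$ rounds.

At the start of a round of type (b),
$$\lambda(K,N\cup Z)=\lambda(K,N). \tag{1}$$
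Indeed, each $z\in Z\setminus N$ is then avoided by some minimum $(K,N)$-set. The intersection of all minimum $(K,N)$-sets is therefore a minimum $(K,N)$-set that avoids $Z$.

*Correctness.* We maintain the invariants
$$A\subseteq K,\qquad K\cap(N\cup Z)=\emptyset,\qquad N\cap R=\emptyset,\qquad d(K\cup R)\le d(R).$$
They hold initially, and the first three are clearly preserved. The set $K\cup R$ changes only when (b) replaces $K$ by the largest minimum $(K,N\cup Z)$-set, which we call $L$. The set $L\cap(K\cup R)$ is a $(K,N)$-set, so (1) gives
$$d\bigl(L\cap(K\cup R)\bigr)\ge\lambda(K,N)=d(L).$$
Submodularity, applied to $L$ and $K\cup R$, then gives $d(L\cup R)\le d(K\cup R)$. This preserves the fourth invariant.

When the procedure returns, all arcs leaving $K$ end in $N$, which is disjoint from $R$. Since $A\subseteq K$ and all of $R$ is reachable from $A$ in $J[R]$, we get $R\subseteq K$. Hence $d(K)=d(K\cup R)\le d(R)$.

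*Number of questions.* Let $e(K,N)$ be the number of arcs from $K$ to $N$, and put
$$\mu=\lambda(K,N)+e(K,N).$$
Neither summand ever decreases. Since $K\cup R$ is a $(K,N)$-set,
$$e(K,N)\le\lambda(K,N)\le d(K\cup R)\le d(R).$$
Thus $0\le\mu\le2d(R)$. Call a round *productive* if it makes a report or increases $\mu$. There are at most $2d(R)+r$ productive rounds.

Every round of type (a) is productive. A round of type (b) that asks a question and is not an advance is also productive: it either reports or increases $e(K,N)$.

Consider an unproductive advance. It replaces $K$ first by $L$ and then by $L\cup\{v\}$. Since $L$ is the *largest* minimum $(K,N\cup Z)$-set,
$$\lambda(L\cup\{v\},N\cup Z)>d(L)=\lambda(K,N)=\lambda(L\cup\{v\},N).$$
The last equality holds because the round is unproductive. So (1) fails at the start of the next round. That round is therefore of type (a), and is productive.

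Each round asks at most one question. Hence the number of questions is at most twice the number of productive rounds. ∎

## 4. The algorithm

Let $G,S,T,k$ be as in Theorem 2. We call the vertices of $T$ *terminals*. Assume that some set $X$ of at most $k$ arcs meets every $S$-cycle. Fix such a set $X$ and put $H=G-X$.

We describe an algorithm that obtains information about $X$ only by guessing bits. Each answer to a question of Explore is one guessed bit. We analyze the run in which all guesses are correct, and at the end we enumerate all bit strings of the required length.

### 4.1 State and notation

The algorithm maintains two global variables: a set $U$ of *live* vertices, initially $V(G)$, and an output arc set $F$, initially empty. The set $U$ only shrinks. Define:

* $R_U(A)$, for $A\subseteq U$: the set of vertices reachable from $A$ in $H[U]$. We write $R_U(v)$ for $R_U(\{v\})$.
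* $x(U)$: the number of arcs of $X$ with both ends in $U$.
* $T_U=T\cap U$.
* $S_U$: the set of vertices of $S\cap U$ that reach a terminal in $G[U]$.

The algorithm can compute $T_U$ and $S_U$. Both sets can only shrink as $U$ shrinks. Every $S$-cycle of $G[U]$ contains a terminal, so it meets both $T_U$ and $S_U$.

The set $R_U(A)$ is a valid hidden set for an exploration of $G[U]$ from $A$. It also satisfies
$$\delta_{G[U]}(R_U(A))\subseteq X. \tag{2}$$

### 4.2 Removing vertices

The variables $U$ and $F$ change only through the following operation.

> **Cut$(A,Z)$.** *Precondition:* $A\subseteq U$, the set $Z$ is $T_U$ or $S_U$, and $R_U(A)\cap Z=\emptyset$.
>
> Run $\mathrm{Explore}(G[U],A,Z)$ with hidden set $R_U(A)$, and let $K$ be the returned set. Add $\delta_{G[U]}(K)$ to $F$, and then remove $K$ from $U$.

**Lemma 4.** Suppose a call $\mathrm{Cut}(A,Z)$ satisfies its precondition and decreases $x(U)$ by $\xi$. With $U$ denoting the live set before the call:

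1. the removed set $K$ contains $R_U(A)$, and $G[K]$ has no $S$-cycle;
2. the call adds at most $\xi$ arcs to $F$ and guesses at most $4\xi$ bits;
3. if $G[U]$ contains a path from $A$ to $Z$, then $\xi\ge1$.

**Proof.** Put $R=R_U(A)$. By the precondition there are no reports. So $K\supseteq R$, and $K$ avoids the original set $Z$. Since $Z$ meets every $S$-cycle of $G[U]$, item 1 follows.

By (2), every arc of $\delta_{G[U]}(R)$ is counted by $x(U)$, and the call removes its tail. Hence
$$d_{G[U]}(K)\le d_{G[U]}(R)\le\xi.$$
Together with Lemma 3, this gives item 2. A path from $A$ to $Z$ must leave $R$, which gives item 3. ∎

### 4.3 The recursion

Call a set $B\subseteq T_U$ *closed* if $R_U(B)\cap T=B$. If $B$ is closed at some time, then $B\cap U$ is closed at every later time, because removing vertices creates no new paths.

The algorithm calls $\mathrm{Solve}(T)$ and outputs $F$.

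> **Solve$(B)$.** *Precondition:* $B$ is nonempty and closed.
>
> Put $\tau=\lceil\log|B|\rceil$. While $B\cap U\ne\emptyset$, perform the following *iteration*. Throughout the iteration, $W$ denotes the value of $U$ at its start. For $z\in B\cap W$, write $\rho(z)=|R_W(z)\cap T|$, and call $z$ *heavy* if $\rho(z)>\tau$.
>
> 1. **Choose a pivot.** Guess whether $B\cap W$ contains a heavy terminal. If so, use $\tau$ bits to guess a heavy terminal $p\in B\cap W$ with the smallest value of $\rho$. If not, let $p$ be the first vertex of $B\cap W$ in a fixed order. Write $R=R_W(p)$.
>
> 2. **Learn the terminals it reaches.** Run $\mathrm{Explore}(G[W],\{p\},T_W\setminus\{p\})$ with hidden set $R$. After each report, drop just the reported vertex from the target set. Let $P$ consist of $p$ and the reported vertices.
>
> 3. **Recurse strictly below the pivot.** Using $|P|$ bits, guess the set $Q$ of those $z\in P$ that do not reach $p$ in $H[W]$. If $Q\neq\emptyset$, call $\mathrm{Solve}(Q)$.
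>
> 4. **Clear $S_U$ from $R$.** Run $\mathrm{Explore}(G[W],\{p\},S_U)$ with hidden set $R$. Whenever it reports a vertex $s$, call $\mathrm{Cut}(\{s\},T_U)$, replace the target set by the new value of $S_U$, and resume.
>
> 5. **Remove the rest of $R$.** Let $Y$ consist of $p$ and the heads of all arcs added to $F$ since this iteration began, including those added in the recursive call. Using $|Y|$ bits, guess $A=Y\cap R\cap U$. Call $\mathrm{Cut}(A,S_U)$.

The sets returned by the explorations from $p$ in Steps 2 and 4 are discarded. The exploration in Step 4 uses the fixed digraph $G[W]$ and the fixed hidden set $R$, even though some of their vertices, possibly including $p$, are no longer live. Only its target set changes.

### 4.4 Correctness

**Lemma 5.** Suppose $\mathrm{Solve}(B)$ is called with its precondition satisfied and all guesses are correct. Then all calls made during its execution satisfy their preconditions, and it terminates with $B\cap U=\emptyset$. In each of its iterations, $P=R\cap T\subseteq B\cap W$, and no vertex of $R$ is live when the iteration ends.

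**Proof.** We use induction on $|B|$. Consider one iteration.

*Step 2.* By Lemma 3, every reported vertex lies in $R$, and the final target set is disjoint from $R$. Hence $P=R\cap T$. Since $B\cap W$ is closed, $P\subseteq B\cap W$.

*Step 3.* At the start of this step we still have $U=W$. Suppose $z\in Q$ reaches a terminal $z'$ in $H[W]$. Then $z'\in P$. Moreover, $z'$ does not reach $p$, as otherwise $z$ would. So $z'\in Q$, and $Q$ is closed. Since $p\notin Q$, we have $|Q|<|B|$. By induction, no vertex of $Q$ is live after Step 3.

*Step 4.* The initial target set avoids $p$, since $S\cap T=\emptyset$. Let $s\in R\cap S_U$ be a reported vertex. We claim that $R_U(s)\cap T=\emptyset$.

Suppose instead that $s$ reaches a terminal $z$ in $H[U]$. Then $z\in R\cap T=P$. As $z$ is live, $z\notin Q$, so $z$ reaches $p$ in $H[W]$. Also $p$ reaches $s$ in $H[W]$. Thus $s$ and $z$ lie in the same strong component of $H$. They are distinct because $S\cap T=\emptyset$. So $s$ lies on a cycle of $H$, contrary to the choice of $X$.

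The call $\mathrm{Cut}(\{s\},T_U)$ therefore satisfies its precondition, and it removes $s$. The new target set is a subset of the old one and omits $s$, as Lemma 3 requires. When the exploration ends, Lemma 3 gives
$$R\cap S_U=\emptyset. \tag{3}$$

*Step 5.* We claim that, just before the call to Cut,
$$R_U(A)=R\cap U. \tag{4}$$
The left side is contained in the right side because $A\subseteq R$ and $U\subseteq W$.

For the converse, let $v\in R\cap U$ and take a path from $p$ to $v$ in $H[W]$. All its vertices lie in $R$. If they are all live, then $p\in A$ and $v\in R_U(A)$. Otherwise let $u$ be the last vertex of the path that is not live, and let $u'$ be its successor. The vertex $u$ was removed during this iteration, by a call to Cut that left $u'$ live. That call added the arc $uu'$ to $F$. Hence $u'\in A$, and the remainder of the path shows that $v\in R_U(A)$. This proves (4).

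By (3) and (4), the call $\mathrm{Cut}(A,S_U)$ satisfies its precondition. By Lemma 4, it removes all remaining vertices of $R$.

In particular, each iteration removes its pivot. So the loop terminates, with $B\cap U=\emptyset$. ∎

**Lemma 6.** If all guesses are correct, the output $F$ has size at most $k$ and meets every $S$-cycle of $G$.

**Proof.** The set $T$ is initially closed, so Lemma 5 applies. Summing Lemma 4(2) over all calls to Cut gives $|F|\le|X|\le k$.

Let $K_1,\dots,K_q$ be the removed sets in order of removal, and let $K_{q+1}$ be the final live set. These sets partition $V(G)$. Every arc from $K_i$ to $K_j$ with $i<j$ belongs to $F$. Thus every cycle of $G-F$ lies inside a single $K_i$.

For $i\le q$, the digraph $G[K_i]$ has no $S$-cycle, by Lemma 4(1). The set $K_{q+1}$ contains no terminal, so $G[K_{q+1}]$ has no $S$-cycle either. ∎

## 5. The number of guessed bits

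We continue to consider the run in which all guesses are correct.

**Lemma 7.** Suppose that an iteration, including its recursive call, removes $\theta$ terminals and decreases $x(U)$ by $\xi$. Then it guesses at most $5\theta+15\xi$ bits outside its recursive call.

**Proof.** By Lemma 5, the iteration removes all of $R$. Together with (2), this gives
$$1\le|P|\le\theta,\qquad d_{G[W]}(R)\le\xi.$$
We account for all guesses.

* Step 1 uses at most $\theta$ bits. If the pivot is heavy, it uses $1+\tau\le\rho(p)=|P|$ bits. Otherwise it uses one bit.
* Step 2 makes $|P|-1$ reports. By Lemma 3 it uses at most $4\xi+2\theta$ bits.
* Guessing $Q$ in Step 3 uses at most $\theta$ bits.
* In Step 4, each reported vertex lies in $S_U$, so it reaches a terminal in $G[U]$. By Lemma 4(3), the resulting call to Cut decreases $x(U)$. There are therefore at most $\xi$ reports, and the exploration from $p$ uses at most $4\xi+2\xi=6\xi$ bits.
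* The calls to Cut in Steps 4 and 5 use at most $4\xi$ bits together, by Lemma 4(2).
* By Lemma 4(2), at most $\xi$ arcs are added to $F$ during the iteration. So guessing $A$ uses $|Y|\le1+\xi\le\theta+\xi$ bits.

These bounds sum to $5\theta+15\xi$. ∎

Say that the initial call $\mathrm{Solve}(T)$ has depth 0.

**Lemma 8.** Every call to Solve has depth at most $2\log^* t$.

**Proof.** Suppose $\mathrm{Solve}(B)$ calls $\mathrm{Solve}(Q)$, which in turn calls $\mathrm{Solve}(Q')$. We show that
$$|Q'|<\log|B|. \tag{5}$$

Let $W,p,\rho,\tau$ refer to the iteration of $\mathrm{Solve}(B)$ that makes the first of these calls. Every $z\in Q$ lies in $B\cap W$ and satisfies $R_W(z)\subseteq R_W(p)\setminus\{p\}$. Hence $\rho(z)<\rho(p)$. Either there was no heavy terminal, or $p$ minimized $\rho$ among the heavy terminals. In both cases $z$ is not heavy, so $\rho(z)\le\tau$.

Let $p'\in Q$ be the pivot of the iteration that calls $\mathrm{Solve}(Q')$, and let $W'\subseteq W$ be the live set at the start of that iteration. Then
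$$Q'\subseteq(R_{W'}(p')\cap T)\setminus\{p'\}\subseteq(R_W(p')\cap T)\setminus\{p'\}.$$
Therefore $|Q'|\le\rho(p')-1\le\tau-1<\log|B|$, proving (5).

By (5), the argument of any call at depth $2\log^* t$ has at most one element. Such a call makes no recursive call, because $Q\subseteq B\setminus\{p\}$. ∎

**Proof of Theorem 2.** Suppose a solution $X$ exists, and consider the correct run.

Fix a depth. The iterations of all calls at that depth occupy disjoint time intervals. The quantities $|T_U|$ and $x(U)$ never increase, and initially they are $t$ and at most $k$. So over these iterations, the values $\theta$ in Lemma 7 sum to at most $t$, and the values $\xi$ sum to at most $k$. By Lemmas 7 and 8, the entire run guesses at most
$$b=(5t+15k)(2\log^* t+1)$$
bits.

The correct run takes polynomial time. Every iteration removes a terminal, so there are at most $t$ iterations at each depth. Outside its recursive call, an iteration performs at most $|V(G)|+3$ explorations, each taking polynomial time.

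Now enumerate all strings of $b$ bits, and run the algorithm with each string as its sequence of guesses. Abandon a run if it exhausts the string, makes a choice that cannot be carried out, or exceeds the polynomial time bound. For each completed run, check that $|F|\le k$ and that $G-F$ has no $S$-cycle. Return the first set $F$ that passes both checks. If none does, answer that there is no solution.

Any returned set is a solution, because it has been checked. If a solution exists, some string begins with the correct guesses, and its output passes the checks by Lemma 6. The total time is $2^b n^{O(1)}$. The runs are performed one after another, so the space is polynomial. ∎
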